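\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1}\ }
\newcommand{\ital}[1]{\medskip\noindent{\em #1}\ }
\newcommand{\qed}{\hspace{.2cm}$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\bdry}{\partial}

\title{{\bf Heegaard splittings, volumes and triangulations of hyperbolic 3-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Heegaard splitting of a closed hyperbolic 3-manifold $M$ determines two subsets of the pants graph of the splitting surface, and two subsets of its spine graph. We show that the distance between the first pair is comparable to the volume of $M$, and that the distance between the second pair is comparable to the least number of tetrahedra in a triangulation of $M$. The constants depend only on the genus, and the splitting is arbitrary. The first comparison carries Brock's theorem on mapping tori over to all closed orientable hyperbolic 3-manifolds. The second proves the hyperbolic case of a conjecture of Lackenby and Purcell.
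\end{abstract}

\section{Introduction}

This paper shows that the volume of a closed hyperbolic 3-manifold, and the number of tetrahedra needed to triangulate it, can be read from any one of its Heegaard splittings, up to factors depending only on the genus.

Let $M=V\cup_\Sigma W$ be a Heegaard splitting of genus $g\ge2$. The {\em pants graph} of $\Sigma$ has a vertex for each pants decomposition and an edge for each elementary move. Let ${\cal P}(V)$ be the set of pants decompositions that contain the boundary of a system of disks cutting $V$ into solid tori. The {\em spine graph} has a vertex for each isotopy class of graphs in $\Sigma$ with all valences at least three and with complement a disk; its edges correspond to edge contractions. Let ${\cal D}(V)$ be the set of spines that contain the boundary of a system of disks cutting $V$ into a ball. Measuring distance in the respective graphs, set
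$$\delta_{\rm P}(\Sigma)=d({\cal P}(V),{\cal P}(W))\qquad\text{and}\qquad
\delta_{\rm Sp}(\Sigma)=d({\cal D}(V),{\cal D}(W)).$$
Write $\Delta(M)$ for the least number of tetrahedra in a triangulation of $M$.

\begin{theorem}\label{main}
For each $g$ there is a $K>1$ such that every genus $g$ Heegaard surface $\Sigma$ of a closed orientable hyperbolic 3-manifold $M$ satisfies
\begin{align}
\tfrac1K\,\delta_{\rm P}(\Sigma)&\le \vol(M)\le K(\delta_{\rm P}(\Sigma)+1),\label{e:vol}\\
\tfrac1K\,\delta_{\rm Sp}(\Sigma)&\le \Delta(M)\le K(\delta_{\rm Sp}(\Sigma)+1).\label{e:tet}
\end{align}
\end{theorem}

The substance is in the lower bounds. The splitting may be weakly reducible or stabilized, and $M$ may have arbitrarily short geodesics.

Brock proved that the volume of a pseudo-Anosov mapping torus is comparable to the Weil-Petersson translation distance of its monodromy \cite{Br2}, and that the Weil-Petersson metric is quasi-isometric to the pants graph \cite{Br1}. For strongly irreducible splittings, (\ref{e:vol}) was announced by Brock and Souto. The survey \cite{Sou} describes their approach by minimal surfaces, and we take the definition of ${\cal P}(V)$ from it. To our knowledge no complete proof has appeared. Volume estimates are known for splittings with bounded combinatorics \cite{BMNS} and for random splittings \cite{Vi}.

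Lackenby and Purcell proved the analogue of Brock's theorem for $\Delta(M)$. They conjectured (\ref{e:tet}), in the form of linear bounds, for all closed orientable 3-manifolds \cite[Conj.~1.7]{LP1}, and proved it in genus one \cite{LP2}. We do not treat non-hyperbolic manifolds, and our $K$ is not explicit.

To pass from triangulations to geometry we show that triangles can be straightened by an isotopy, and not just by a homotopy.

\begin{theorem}\label{straight}
Let $P$ be a finite connected complex of triangles, piecewise smoothly embedded in a closed orientable hyperbolic 3-manifold $M$ and carrying $\pi_1(M)$. For each $\epsilon>0$ there is an ambient isotopy after which every triangle of $P$ has area less than $\pi+\epsilon$.
\end{theorem}

The proof of theorem~\ref{main} reduces it to the theorems of \cite{Br1} and \cite{LP1} on products $F\times I$. In outline:
\begin{itemize}
\item Theorem~\ref{straight} implies that filling in all the Margulis tubes of $M$ takes at most a constant times $\Delta(M)$ tetrahedra. This step is needed only for (\ref{e:tet}).
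\item A surface of bounded area with no small compressions is isotopic to a subcomplex of a triangulation not much larger than the geometric one. Sweepouts supply such surfaces.
\item After each cut we discard the metric. We give each piece a new hyperbolic structure with right-angled boundary, which records a marking of the boundary and keeps the next sweepout inside the piece.
\item After boundedly many cuts only products, single handles and solid tori remain. We reassemble these into a path on $\Sigma$.
\end{itemize}
Section~\ref{s:voc} collects definitions and known results. Sections~\ref{s:straight} and~\ref{s:cut} carry out the first three steps, and section~\ref{s:proof} the last.

\section{Vocabulary}\label{s:voc}

Manifolds are oriented and isotopies are ambient. A triangulation is a collection of tetrahedra with faces identified in pairs. We write $a\lesssim b$ if $a$ is at most a universal constant times $b$. The terms {\em bounded}, {\em uniform}, {\em definite}, {\em finite list} and $O(\cdot)$ allow dependence on $g$ alone. All closed surfaces have topology bounded in this sense. A {\em meridian} of a surface in a 3-manifold is an essential simple closed curve on it that bounds a disk in its complement.

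We prove (\ref{e:vol}) and (\ref{e:tet}) together, using an index $i\in\{0,1\}$. The value $0$ refers to volume and the value $1$ to tetrahedra.

\head{Markings.} For each genus $h\ge1$ fix a surface $S_h$ with a one-vertex triangulation. Fix also finitely many essential simple closed curves, including one of each topological type, whose Dehn twists generate $\Mod(S_h)$. Let $|f|_1$ be word length in these twists, and $|f|_0$ word length in the set of all their powers. A {\em marking} of a connected surface $F$ is an isotopy class of orientation preserving homeomorphisms $m\colon S_h\to F$. Put $d_i(m,m')=|m^{-1}m'|_i$. Disconnected surfaces are marked componentwise.

Let $h\ge2$. By the \v{S}varc-Milnor argument, $d_1$ is quasi-isometric to the spine graph and to the flip graph of one-vertex triangulations. Likewise $d_0$ is quasi-isometric to the pants graph, since the stabilizer of a pants decomposition is virtually generated by its twists.

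\head{Size.} A compact 3-manifold $Z$ is {\em marked} if its boundary is. Its {\em size} $s_1(Z)$ is the least number of tetrahedra in a triangulation extending the marked triangulation of $\bdry Z$. The size $s_0(Z)$ is defined in the same way, except that we may first remove an open tubular neighborhood of any link. Dehn filling does not increase simplicial volume \cite[Ch.~6]{Th}, so a closed $Z$ has simplicial volume $\lesssim s_0(Z)\le s_1(Z)$.

\begin{lem}[Brock; Lackenby-Purcell]\label{product}
If $F$ is connected of genus at least two and the ends of $F\times I$ are marked by $m$ and $m'$, then $d_i(m,m')=O(s_i(F\times I))$.
\end{lem}

\head{Proof:} For $i=1$ this is \cite[Thm.~1.4]{LP1}. For $i=0$, push a fixed hyperbolic structure on $S_h$ forward by $m$ and $m'$, and let $Q$ be the quasi-Fuchsian manifold with this conformal boundary. By \cite{Br1}, $d_0(m,m')$ is bounded linearly by the volume of the convex core of $Q$.

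By Sullivan's theorem \cite{EM} we can identify $F\times I$ with the 1-neighborhood of the core so that the boundary triangulations are uniformly Lipschitz. Straighten the $s_0$ tetrahedra of the link exterior, and extend the homotopy over the solid tori. The boundary sweeps out bounded volume, and each straight tetrahedron has bounded volume. Each solid torus lifts to a cover with cyclic fundamental group, where the gradient of a Busemann function gives a primitive of the volume form of norm $1/2$. By Stokes' theorem it contributes at most $\pi/2$ for each boundary triangle. So the core has volume $O(s_0)$. \qed

\begin{lem}\label{collar}
Let the connected surface $F$ be triangulated with $k$ triangles, and let $\alpha$ be an essential simple closed curve in the 1-skeleton. There is a marking $m$, with $m^{-1}(\alpha)$ in a finite list, such that a triangulation of $F\times I$ with $O(k)$ tetrahedra joins the given triangulation to the marked one. The marked edges are homotopic to edge loops of length $O(k)$.
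\end{lem}

\head{Proof:} Extend $\alpha$ to a subgraph $\Gamma$ of the 1-skeleton that has no leaves and whose complement is one or two disks. Forgetting vertices of valence two, $(F,\Gamma,\alpha)$ belongs to a finite list. Now $\Gamma\times I$ cuts $F\times I$ into balls. Keep the given triangulation on the bottom and only the coarse graph on the top, and cone off the 2-cells and 3-cells. Finish with a fixed triangulated product for each member of the list. \qed

\head{Simple polyhedra.} A {\em simple polyhedron} is a 2-complex with the local structure of the dual 2-skeleton of a triangulation. We use the following properties of Matveev's complexity $c$ of closed 3-manifolds \cite[Ch.~2]{Ma}. If a simple polyhedron in $M$ has complement a union of open balls, then $c(M)$ is at most its number of vertices; thus $c\le\Delta$. Complexity is additive under connected sum, as is simplicial volume. For irreducible manifolds $\Delta\le c+2$.

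\begin{theorem}[Lackenby-Purcell \cite{LP2}]\label{lens}
Let $N$ be the union of two solid tori whose meridians are distinct slopes $a$ and $\mu$. Suppose the geodesic from $a$ to $\mu$ crosses $k$ triangles of the Farey tessellation. Then $k\lesssim\Delta(N)\lesssim k+1$. In particular $\Delta(N)\lesssim|a\cdot\mu|$.
\end{theorem}

\head{Tubes.} Fix a Margulis number $\epsilon_0<1$. Fix also a length below which the Margulis tube of a closed geodesic has radius $R\ge2$, and call primitive geodesics below that length {\em short}. If a short geodesic $\gamma$ has complex length $\ell+\sqrt{-1}\,\theta$, put
$$\tau_\gamma=(\theta+\sqrt{-1}\,\ell)/2\pi.$$
Let $\tw(\gamma)$ be the number of Farey edges separating $\tau_\gamma$ from $\infty$, and let $\tw(M)=\sum\tw(\gamma)$, summed over the short geodesics.

Let $T_\gamma$ be the flat torus ${\mathbb C}/({\mathbb Z}+\tau_\gamma{\mathbb Z})$ scaled by $2\pi\sinh R$. Its slope $\infty$ is the meridian. In cylindrical coordinates one checks that the shell between radii $R-1$ and $R$ is 4-bi-Lipschitz to $T_\gamma\times[0,1]$, and that $T_\gamma$ has systole at least $\epsilon_0/2$. Each torus of radius at least 1 is 2-bi-Lipschitz to a rescaling of $T_\gamma$. The three slopes of the Farey triangle containing $\tau_\gamma$ are the sides of a non-obtuse lattice triangle. Each therefore has length at most twice the area divided by the systole.

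\begin{lem}\label{fill}
Consider a tube of radius at least 1 about a short geodesic $\gamma$, whose boundary has definite systole. A uniformly bi-Lipschitz triangulation of its boundary with $k$ triangles extends over the tube with $O(k+\tw(\gamma))$ tetrahedra.
\end{lem}

\head{Proof:} Apply lemma~\ref{collar}. The marked slopes and the three slopes above have length $O(k)$ on a torus of area comparable to $k$, so they meet $O(k)$ times. Hence $O(k)$ flips lead to the triangle containing $\tau_\gamma$, and $\tw(\gamma)$ more lead to a triangle containing the meridian. Each flip costs one tetrahedron. \qed

\head{Sweepouts.} We use min-max theory only through the next statement.

\begin{theorem}[Simon-Smith; Ketover]\label{minmax}
Let $F_t$, $t\in[0,1]$, be an isotopy of a closed surface of genus $h$ in a closed hyperbolic 3-manifold. It can be deformed, keeping $F_0$ and $F_1$ fixed, so that
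$$\area(F_t)\le\max\{\area(F_0),\area(F_1),4\pi h\}+1\quad\text{for all }t.$$
\end{theorem}
Indeed, if the min-max width exceeds the areas of both ends, it equals $\sum n_j\area(\Gamma_j)$ for closed minimal surfaces $\Gamma_j$. Their genera $h_j$ satisfy
$$\sum_{\rm orientable}n_jh_j+\tfrac12\sum_{\rm non\text{-}orientable}n_j(h_j-1)\le h$$
(see \cite{Ke} and \cite[Sec.~2]{CGK}). By Gauss-Bonnet the width is then at most $4\pi h$.

\head{Heegaard splittings.} A compression body $C$ has outer boundary $\bdry_+C$ and inner boundary $\bdry_-C$. A splitting into two compression bodies is {\em strongly irreducible} if both sides have meridians and every meridian of one side meets every meridian of the other.

\begin{theorem}[Scharlemann \cite{Sc}]\label{local}
Let $F$ be a strongly irreducible Heegaard surface of a compact 3-manifold $Z$.
\begin{enumerate}
\item An essential curve on $F$ that bounds an embedded disk in $Z$ transverse to $F$ is a meridian.
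\item Suppose $F$ meets the boundary of a solid torus $T$ in essential non-meridional curves. Then $F\cap T$ consists of boundary-parallel annuli and at most one other component. That component is obtained from one or two such annuli by adding a tube along an arc parallel to $\bdry T$.
\end{enumerate}
\end{theorem}

Every unstabilized splitting of a closed hyperbolic $M$ is the amalgamation of a {\em generalized splitting}
$$M=(V_1\cup_{\Sigma_1}W_1)\cup_{F_1}(V_2\cup_{\Sigma_2}W_2)\cup_{F_2}\cdots$$
with at most $g$ stages \cite{ST,SSS}. Here the surfaces $F_j=\bdry_-W_j=\bdry_-V_{j+1}$ are incompressible with components of genus at least two, and each component of $V_j\cup W_j$ is split either strongly irreducibly or as a product. To {\em amalgamate} two stages is to attach the 1-handles of $V_{j+1}$ before the 2-handles of $W_j$.

\section{Straightening by isotopy}\label{s:straight}

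To prove theorem~\ref{straight} we pull the 1-skeleton tight, and show that the universal cover of its complement becomes CAT$(-1)$. This resembles the shrinkwrapping of Calegari and Gabai \cite{CG} and Soma's version with branched covers \cite{So}. Their obstacles are closed geodesics, whereas ours is an arbitrarily knotted graph.

\head{Nets.} Let $G$ be the 1-skeleton of $P$, and let $L$ be the infimum of the lengths of graphs isotopic to $G$. A {\em net} is a finite embedded graph $\Lambda$ with geodesic edges. Thicken it by small round balls $B_v$ about the vertices, joined by much thinner cylinders about the edges. We say $\Lambda$ {\em carries} $G$ with weights $m_e$ if $G$ is isotopic into the thickening so as to meet the cylinder about each edge $e$ in $m_e$ parallel strands. Inside the balls $G$ may be knotted in any way. Shrinking the thickening shows that $L\le\sum m_e\ell(e)$. We call $\Lambda$ {\em taut} if equality holds.

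For each $\epsilon>0$ there is a {\em crushing map}: a smooth $(1+\epsilon)$-Lipschitz map of $M$ that sends a neighborhood of $\Lambda$ into $\Lambda$ and is a $C^1$-limit of diffeomorphisms isotopic to the identity. To build it, collapse thin cylinders radially onto the edges, tapering off near the vertices, and then collapse small balls to the vertices.

\begin{lem}
Some taut net carries $G$.
\end{lem}

\head{Proof:} Take a minimizing sequence $G_n$ converging as varifolds to $\nu$, and in the Hausdorff metric to a set $\Lambda$. No isotopy lowers the mass of $\nu$ below $L$, so $\nu$ is stationary. The $G_n$ are connected and have diameter bounded below, so $\nu$ has support $\Lambda$ and density at least $1/2$ there. Allard and Almgren \cite{AA} show that, off a closed set of measure zero, such a varifold is locally a geodesic arc with constant density. They also show that if these densities are integers then $\Lambda$ is a net, with constant density on each edge.

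Let $J$ be a small arc with density $\theta$. Among the cross-sections of a thin cylinder over $J$ that are transverse to $G_n$, choose one meeting $G_n$ least often. After passing to a subsequence it meets $G_n$ in $m\le\theta$ points, by the coarea formula. For large $n$ a crushing map sends the part of $G_n$ over $J$ into $J$. Follow it by a diffeomorphism that stretches a tiny interval around the chosen cross-section over nearly all of $J$. The image still has length at least $L$, counted with multiplicity. In the limit,
$$L\le(1+\epsilon)(L-\theta\ell(J))+m\ell(J).$$
As $\epsilon$ is arbitrary, $\theta=m$. Thus $\Lambda$ is a net.

For large $n$ the graph $G_n$ lies in the thickening of $\Lambda$, and each cylinder has a cross-section meeting it in $m_e\le\theta_e$ points. Stretching a neighborhood of that cross-section over the cylinder shows that $\Lambda$ carries $G$ with $\sum m_e\ell(e)\le L$. \qed

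\head{Loops at a vertex.} Fix a taut net $\Lambda$, subdivided so as to be a subcomplex of a geodesic simplicial triangulation ${\cal K}$ of $M$. Let $E$ be the exterior of a very thin neighborhood of $G$, and let $U_v=E\cap B_v$. Collapsing the end disks of the cylinders identifies $\bdry B_v$ with the unit tangent sphere at $v$. We measure paths on $\bdry B_v$ in this sphere.

A {\em cap} is a closed round disk $H$ in the sphere, of radius less than $\pi/2$, with no edge direction on its boundary. Every loop shorter than $2\pi$ lies in the interior of a cap. The part of $\bdry U_v$ over $H$ is a planar surface $\Omega_H$, with one hole for each strand leaving through $H$.

\begin{lem}\label{cap}
A loop in $\Omega_H$ that is shorter than $2\pi$ and null-homotopic in $U_v$ is null-homotopic in $\Omega_H$.
\end{lem}

\head{Proof:} Suppose some loop of length less than $l<2\pi$ is a counterexample. Keep the radius $\rho$ of $B_v$ fixed, and let the widths of the cylinders tend to zero. The loop then has a representative shorter than $l$ in the round angular metric of $\bdry B_v$, which we use from now on.

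We first make the loop simple. Make $\bdry\Omega_H$ strictly convex by a $C^0$-small conformal change. Let $\widehat\Omega$ be a component of the preimage of $\Omega_H$ in the universal cover of $U_v$. A shortest essential loop $\sigma$ in $\widehat\Omega$ is a simple closed geodesic. Curves on the boundary of a simply connected 3-manifold cross an even number of times. If a translate of $\sigma$ crossed $\sigma$, it would therefore do so twice, and exchanging arcs would give an essential loop with corners and no greater length. So $\sigma$ covers a simple curve in $\Omega_H$. By the loop theorem, applied to an annulus around it, this curve bounds a disk $D'$ in $U_v$. We may take it to be a polygon of length less than $l$. It also bounds a disk $D\subset H$, and $D$ meets $G$.

Next we find a point $o\in D$ within distance $l/4$ of all of $D$ in the path metric of $D$. This metric is locally CAT(1). It has no simple closed geodesics, since every simple polygon in a cap has a convex corner. So $D$ is CAT(1) \cite[II.5.4]{BH}. Take two points bisecting $\bdry D$, and let $o$ be their midpoint. By comparison with the sphere, $\bdry D$ lies in the ball of radius $l/4$ about $o$. That ball is contractible, so it is all of $D$.

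Now we shorten $G$. Fix a small $s>0$ depending only on $\rho$ and $l$. After an isotopy of $B_v$ rel boundary, the ball bounded by $D\cup D'$ is the truncated cone
$$B'=\{\exp_v(tx): x\in D,\ s/2\le t\le\rho\}.$$
Let $x\in D\cap G$. The cone over a shortest path in $D$ from $o$ to $x$ unrolls to a hyperbolic sector of angle at most $l/4<\pi/2$. In this sector the geodesic from $\exp_v(so)$ to $x$ is monotone in the radial coordinate, and it has length at most $\rho-\frac12s\cos(l/4)$. After a perturbation these paths form an embedded star in $B'$. By monotonicity its arms form a braid, so the star is unknotted.

By the Alexander trick, $G\cap B'$ is isotopic rel boundary to a graph that agrees with this star outside a tiny ball and has tiny length inside it. In the same way we replace the rest of $G\cap B_v$ by radii of length $\rho$. Shrinking the other balls gives total length at most $L-\frac12s\cos(l/4)+o(1)$, which is impossible. \qed

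\head{A branched cover.} Let $\kappa\colon M\to M$ collapse each $B_v$ to $v$ and each cylinder to its edge, and map the remainder diffeomorphically to $M-\Lambda$. Let $\widetilde E$ be the universal cover of $E$, and let $Y$ be the space of components of fibers of the induced map $\widetilde E\to M$. This map factors as
$$\widetilde E\stackrel{q}{\longrightarrow}Y\stackrel{p}{\longrightarrow}M.$$
Lifting the simplices of ${\cal K}$ makes $Y$ a piecewise hyperbolic complex with finitely many shapes. It is simply connected because $q$ has connected fibers. Each edge of $G$ has an annulus around it in $\bdry E$. We call the $q$-image of a lift of this annulus a {\em lift} of the edge; it is an edge path in $Y$.

\begin{lem}\label{cat}
The fibers of $q$ are simply connected, $Y$ is {\rm CAT}$(-1)$, and the lifts of the edges of $G$ are geodesics.
\end{lem}

\head{Proof:} Assign to each simplex of ${\cal K}$ the fundamental group of the part of $E$ over its open star. This is $\pi_1(U_v)$ for a vertex of $\Lambda$, the group of a punctured cross-section for an edge of $\Lambda$, and trivial otherwise. Lemma~\ref{cap}, applied to loops of length zero, shows that edge groups inject into vertex groups. We obtain a complex of groups, whose fundamental group is $\pi_1(E)$ by van Kampen's theorem.

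We check that its local developments are CAT$(-1)$. Over an edge of $\Lambda$ the link is a union of lines. Over a vertex $v$ the link ${\cal L}$ is the preimage of $E\cap\bdry B_v$ in the universal cover of $U_v$, with each component over an end disk collapsed to a point. It is locally CAT(1), so by \cite[II.5.4]{BH} we need only exclude closed geodesics shorter than $2\pi$.

Such a geodesic lies over a cap $H$, and comes from a loop in $\Omega_H$ that is null-homotopic in $U_v$. By lemma~\ref{cap} it lifts to a closed local geodesic in the corresponding quotient ${\cal L}'$ of the universal cover of $\Omega_H$. Central projection of $H$ to a plane makes ${\cal L}'$ a complete, simply connected branched cover of a Euclidean disk, hence CAT(0). The projection preserves straight lines and pairs of opposite directions, so it preserves the condition that an angle be at least $\pi$. We get a closed local geodesic in a CAT(0) space, which is absurd.

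By \cite[III.$\mathcal C$.4.17] the local groups inject into $\pi_1(E)$, and the development $Y$ is CAT$(-1)$.

Finally, suppose a lifted edge makes an angle less than $\pi$ over $v$. Its strand enters and leaves $B_v$ through two distinct holes $h_1$ and $h_2$. These are joined on $\bdry B_v$ by a path $w$ that is shorter than $\pi$ and is homotopic in $U_v$ to a path along the strand. With suitable orientations, $h_1wh_2^{-1}w^{-1}$ is null-homotopic in $U_v$ and shorter than $2\pi$. It lies in some $\Omega_H$ and is nonzero in $H_1(\Omega_H)$, contradicting lemma~\ref{cap}. \qed

\head{Proof:} {\em (of theorem~\ref{straight})} A triangle of $P$ meets $E$ in a disk with boundary $\beta\subset\bdry E$. Lift $\beta$ to $\widetilde E$. By lemma~\ref{cat}, its $q$-image is homotopic within $p^{-1}(\Lambda)$ to a geodesic triangle. By Reshetnyak's majorization theorem \cite{Re}, this triangle bounds a Lipschitz disk $w\colon D\to Y$ of area at most $\pi$.

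Let $N$ be an open regular neighborhood of $\Lambda$ that a crushing map sends into $\Lambda$. Choose a compact subsurface $A\subset D$ that is a neighborhood of $(pw)^{-1}(\Lambda)$ and has $pw(A)\subset N$. Outside $A$ the map $w$ lifts uniquely to $\widetilde E$. By lemma~\ref{cat}, small balls in $Y$ have simply connected $q$-preimages. Hence over $p^{-1}(N)$ the map $q$ is a bijection on components and an isomorphism on their fundamental groups. The lift therefore extends across $A$, staying over $N$, with boundary values $\beta$.

Project the resulting disks to $E$. Apply a diffeomorphism isotopic to the identity that agrees with $\kappa$ off a small neighborhood of the thickening, and then a diffeomorphism $C^1$-close to the crushing map. The images of the sets $A$, and the part of $P$ outside $E$, now have arbitrarily small area. So each $\beta$ bounds a singular disk in $E$ of area less than $(1+\epsilon)^2\pi+\epsilon$.

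Make $\bdry E$ strictly convex by a $C^0$-small conformal change. By Meeks and Yau \cite{MY}, disjoint null-homotopic simple curves on a convex boundary bound least area disks that are embedded and disjoint. As $G$ is connected and lies in no ball, $E$ is irreducible. So these disks are isotopic rel boundary to the disks $P\cap E$. Renaming $\epsilon$ finishes the proof. \qed

\head{The cost of twisting.} We apply theorem~\ref{straight} through the next lemma. Its proof collapses parallelity bundles, as in \cite{Ma} and \cite{LP1}.

\begin{lem}\label{cable}
Let $P$ be the simple polyhedron dual to a triangulation of the closed hyperbolic manifold $M$ with $t$ tetrahedra. Let $T_j$ be disjoint solid tori with essential cores, and let $a_j\subset\bdry T_j$ be essential non-meridional curves, all in general position. Put $k_j=|a_j\cap P|$ and $k=\sum k_j$. Let $N_j$ be the union of $T_j$ and a solid torus with meridian $a_j$. Then $\sum\Delta(N_j)\lesssim t+k$.
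\end{lem}

\head{Proof:} The components of $M-P$ are balls, so $k_j\ge1$. By theorem~\ref{lens} we may discard each $j$ for which $a_j$ has intersection number at most $2k_j$ with the meridian of $T_j$. Isotope the remaining pairs $(T_j,a_j)$, without increasing any $k_j$, to minimize first the number of vertices and then the number of components of the graph $P\cap\bigcup\bdry T_j$.

Every region of $\bdry T_j-P$ lies in a disk of $\bdry T_j$. Indeed, its loops are null-homotopic in $M$. If one were essential in the torus, a boundary curve of the region would be a meridian meeting $a_j$ at most $2k_j$ times.

In fact every region is a disk. Otherwise the regions have a compressing disk $D$ in $M-P$, and $\bdry D$ bounds a disk $D'\subset\bdry T_j$ that meets $P$. Push $a_j$ out of $D'$ into the region containing $\bdry D$, and replace $D'$ by $D$. This is an isotopy, contradicting minimality. So the tori meet the faces of $P$ in arcs, and they cut $M-P$ into balls.

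The arcs cut each face into pieces arranged in a tree. A leaf of the tree contains one of the $6t$ corners of $P$ or is a bigon. Each bigon meets some $a_j$, since otherwise we could push the torus across it and remove two vertices. Thus there are at most $6t+2k$ leaves. Call a piece a {\em strip} if it has exactly two sides on the tori, contains no corner, and misses the $a_j$. The branch vertices of a tree have total valence at most three times the number of leaves. So the pieces other than strips have $\lesssim t+k$ sides in all.

Let ${\cal B}$ be a thin neighborhood in $T_j$ of the strips and of the edge segments with both ends on $\bdry T_j$. It is an $I$-bundle over a surface, and its horizontal boundary misses $a_j$. Form a simple polyhedron in $N_j$ from
\begin{itemize}
\item the part of $(P\cap T_j)\cup\bdry T_j$ outside ${\cal B}$,
\item the vertical boundary and the middle surface of ${\cal B}$, and
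\item a meridian disk bounded by $a_j$ in the added solid torus.
\end{itemize}
Its complement consists of balls: those in $T_j$ have only lost collars, and the one outside has only gained collars. Its vertices are of four kinds. There are vertices of $P$, ends of edge segments issuing from these, points of $a_j\cap P$, and one vertex for each side along which a non-strip meets the vertical boundary of ${\cal B}$. Summing over $j$ gives $\lesssim t+k$ vertices. Since $\Delta(N_j)\le c(N_j)+2k_j$, the lemma follows. \qed

\begin{prop}\label{twist}
Every closed hyperbolic 3-manifold satisfies $\tw(M)\lesssim\Delta(M)$.
\end{prop}

\head{Proof:} Let $t=\Delta(M)$. Coning its faces divides the dual polyhedron $P$ into $6t$ triangles. By theorem~\ref{straight} we may assume $\area(P)<20t$.

Suppose $\tw(\gamma)>0$. Let $a_\gamma$ be the third vertex of the Farey triangle just below the lowest edge separating $\tau_\gamma$ from $\infty$. The geodesic from $a_\gamma$ to $\infty$ crosses more than $\tw(\gamma)$ triangles. The closed geodesics of slope $a_\gamma$ foliate $T_\gamma$ with transverse length at least half the systole. By the area formula, some leaf on some torus of the shell is in general position and meets $P$ in $\lesssim\area(P\cap\text{shell})$ points. The shells are disjoint, so these leaves meet $P$ in $\lesssim t$ points altogether. Apply lemma~\ref{cable} and theorem~\ref{lens}. \qed

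\section{Cutting along surfaces}\label{s:cut}

Call a connected marked 3-manifold $Z$ {\em admissible} if it is closed and hyperbolic, or if it is irreducible, has no ${\mathbb Z}^2$ in its fundamental group, and has nonempty boundary with all components of genus at least two. The boundary may be compressible.

\head{Mirrors.} On each $S_h$ fix a simplicial triangulation in which every 3-cycle bounds a triangle and every 4-cycle has a diagonal. The markings carry the dual cells to $\bdry Z$. Declare these $b$ faces to be mirrors meeting at right angles. For admissible $Z$ the resulting orbifold is Haken and atoroidal, hence hyperbolic. This is Thurston's orbifold trick \cite[Ch.~19]{Ka}.

Thus $Z$ becomes a hyperbolic manifold with convex right-angled boundary. It embeds in a closed hyperbolic manifold $\widehat Z$, made by reflection from $2^b$ copies of $Z$. If $Z$ is closed put $\widehat Z=Z$. Define
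$$n_i(Z)=\vol(\widehat Z)+i\cdot\tw(\widehat Z).$$

\begin{lem}\label{mirror}
Let $Z$ be admissible.
\begin{enumerate}
\item The markings of $\bdry Z$ are uniformly bi-Lipschitz, $\bdry Z$ has a definite collar, and it enters the Margulis tubes of $\widehat Z$ only to bounded depth.
\item If $Z$ is a connected summand of a marked manifold $Z'$, for instance if $Z'=Z$, then $n_i(Z)=O(s_i(Z'))$.
\end{enumerate}
\end{lem}

\head{Proof:} (1) We use Basmajian's argument \cite{Ba}. The copies of any one face form an embedded totally geodesic surface of bounded area in $\widehat Z$. Let $\Pi$ and $\Pi'$ be disjoint planes in ${\mathbb H}^3$ covering such surfaces, at distance $d$. Consider the translates of $\Pi'$ by the side-preserving stabilizer of $\Pi$. They are disjoint and equidistant from $\Pi$, so they bound disjoint half-spaces. Their projections to $\Pi$ are then disjoint disks of radius $\log\coth(d/2)$. The area bound gives a definite lower bound for $d$.

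Disjoint faces of a right-angled convex polyhedron span disjoint planes. So non-adjacent sides of each face are a definite distance apart, the faces range over a compact family of polygons, and the collar exists. Through each point of $\bdry Z$ pass two non-commuting loops of bounded length. This bounds its depth in any tube.

(2) Reflect $Z'$ in the faces of $\bdry Z$, and double along any remaining boundary. The result is closed, has size $O(s_i(Z'))$, and has $\widehat Z$ as a summand. By additivity $\vol(\widehat Z)=O(s_i(Z'))$. For $i=1$ also $\Delta(\widehat Z)=O(s_1(Z'))$, and proposition~\ref{twist} applies. \qed

Theorem~\ref{minmax} now gives isotopies of bounded area inside $Z$. Given an isotopy in $Z$ whose ends have bounded area, deform it in $\widehat Z$ and lift the result to the cover corresponding to $\pi_1(Z)$. There $Z$ is convex. So this cover can be pushed into $Z$ by a uniformly Lipschitz embedding that is uniformly bi-Lipschitz on $Z$ and avoids a definite collar of $\bdry Z$. We call the resulting isotopy a {\em bounded sweepout}.

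\head{Cells and small loops.} Keep only those short geodesics in $Z$ whose length is below a suitable definite constant, and shrink their tubes by a bounded amount. We obtain {\em tubes} of radius at least 1, at distance at least 1 from each other and from $\bdry Z$, whose complement has uniformly bounded geometry. Fix a definite $r>0$ much smaller than all the scales so far, including the injectivity radius of that complement.

A {\em site} is a tube or a point outside the tubes. A loop is {\em $s$-small} if it lies in the open $s$-neighborhood of a site. A {\em compressing loop} of a surface $F\subset Z$ is a loop that is essential in $F$ and null-homotopic in $Z$. From now on $F$ has bounded area and avoids a definite collar of $\bdry Z$, and each of its components has non-abelian image in $\pi_1(Z)$.

By bounded geometry, the complement of the tubes has a triangulation with $O(\vol(Z))$ uniformly bi-Lipschitz tetrahedra of diameter less than $r/10$ (cf.\ \cite{Th,KR}). We call the tetrahedra and tubes {\em cells}. Averaging over small perturbations, we may move the cells by less than $r/10$ so that $F$ is transverse to them and meets the 1-skeleton in $O(\area(F))=O(1)$ points. All this remains true if one tube is first enlarged by $10r$.

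Let $U$ be a ball, or a solid torus with essential core, whose boundary is transverse to $F$. Suppose $D\subset U$ is a compressing disk for $F\cap U$, and $\bdry D$ bounds a disk $D'\subset F$. By irreducibility, replacing $D'$ by $D$ is an isotopy; call it a {\em swap}. It removes curves from $F\cap\bdry U$. A loop crossing $D'$ can be rerouted through $D$, and a loop crossing $D$ can be pushed off it. So a swap neither creates nor destroys compressing loops in $U$. Performing all possible swaps and applying the loop theorem, we see that {\em if $U$ contains a compressing loop then it contains a meridian.}

\begin{lem}\label{cut}
Suppose no cell contains a compressing loop of $F$. We allow one exception: $F$ may be a strongly irreducible Heegaard surface with meridians of both sides in the interior of one tube. Then $F$ is isotopic to a subcomplex of a triangulation that subdivides the cells and has $O(n_i(Z))$ tetrahedra. For $i=0$ this is a triangulation of the exterior of a link.

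A union of cells that had a compressing loop in its interior still has one. Moreover, $F$ can be marked so that the pieces of $Z$ cut along $F$ have size $O(n_i(Z))$.
\end{lem}

\head{Proof:} Perform swaps inside cells for as long as possible. Each removes a component of the intersection of $F$ with the 2-skeleton, so the process stops. The hypothesis persists, as do compressing loops in unions of cells. Afterwards $F$ meets each tetrahedron in disks. It meets each unexceptional tube in an incompressible surface, that is, in disks and boundary-parallel annuli.

Let $T$ be the exceptional tube. A null-homotopic curve of $F\cap\bdry T$ misses meridians of both sides, so it is inessential in $F$ by theorem~\ref{local}(1). Not all the curves are null-homotopic, for then $F\cap T$ would carry $\pi_1(F)$. So the curves that are essential on $\bdry T$ are non-meridional. Each curve that is trivial on $\bdry T$ bounds a disk of $F\cap T$, since an innermost exception would give a swap. Remove from $T$ the balls cut off by these disks and apply theorem~\ref{local}(2). The rest of $F\cap T$ consists of boundary-parallel annuli with one added tube. Sliding its feet around the annuli, we may take this tube to follow a simplicial arc of $\bdry T$.

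No circle of intersection lies inside a face, since it would bound disks on both sides. So $F$ has boundedly many pieces, each with boundedly many sides. Subdivide the tetrahedra along them. If $F$ meets a tube in meridian disks, it cuts the tube into balls, which we cone off. Otherwise its pieces can be stacked in a boundary collar of the tube having boundedly many product layers. So far we have used $O(\vol(Z))$ tetrahedra. For $i=1$ fill in the remaining solid tori by lemma~\ref{fill}.

By lemma~\ref{mirror}(1), the triangulation of $\bdry Z$ differs from the marked one in one of a finite list of ways. Mark $F$ by applying lemma~\ref{collar}, attaching the same collar to both sides. \qed

Taking $F$ empty gives
\begin{equation}\label{e:size}
s_i(Z)=O(n_i(Z)).
\end{equation}

The next proof labels the surfaces of a sweepout by the side to which they compress, as in \cite{BCW}.

\begin{lem}\label{thick}
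A strongly irreducible Heegaard surface $F$ of an admissible $Z$ can be marked so that both compression bodies have size $O(n_i(Z))$.
\end{lem}

\head{Proof:} A compression body is a regular neighborhood of its inner boundary together with a graph. So $F$ has positions of bounded area with an arbitrarily tiny meridian on either chosen side. Join two such positions by a bounded sweepout $F_t$. If some $F_t$ has no $r$-small compressing loop, apply lemma~\ref{cut}.

Otherwise every $F_t$ has an $r$-small meridian. Having one on a given side is an open condition, so some $F_t$ has $r$-small meridians $\alpha$ and $\beta$ on opposite sides. They meet at a point $x$. Suppose $x$ is more than $4r$ from every tube. Then $\alpha\cup\beta$ lies inside a ball, whose boundary meets $F_t$ only in inessential curves by theorem~\ref{local}(1). The ball would then carry $\pi_1(F_t)$, which is impossible.

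So $\alpha\cup\beta$ lies within $6r$ of a tube $T$. Every $r$-small meridian meets $\alpha$ or $\beta$, and hence lies within $8r$ of $T$. Enlarge $T$ by $10r$. No other cell then contains a compressing loop, and lemma~\ref{cut} applies with $T$ exceptional. \qed

\begin{lem}\label{meridian}
Let $C$ be an admissible compression body that is not a product. There is a parallel copy $F$ of $\bdry_+C$, with a marking $m$ and a meridian $\alpha$, such that both sides of $F$ have size $O(n_i(C))$ and $m^{-1}(\alpha)$ lies in a finite list.
\end{lem}

\head{Proof:} Take a bounded sweepout $F_t$ from a copy of $\bdry_+C$ to a surface with a tiny meridian. Let $\rho(t)$ be the infimum of those $s\le2r$ for which $F_t$ has an $s$-small compressing loop, or $2r$ if there are none. This function is continuous. By lemma~\ref{mirror}(1) and the choice of $r$ we have $\rho(0)=2r$, while $\rho(1)<r$. Choose $F=F_t$ with $\rho(t)=r$.

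Then $F$ has a $\frac32r$-small compressing loop. If its site is within $4r$ of a tube, let $B$ be the $6r$-neighborhood of that tube. Otherwise let $B$ be the $2r$-ball about the site. Choose the cells so that $B$ is a union of cells. No single cell contains a compressing loop, so lemma~\ref{cut} makes $F$ a subcomplex. Some component $X$ of $F\cap B$ still contains a compressing loop.

We claim that $F$ has a simple compressing loop that is simplicial after a bounded subdivision. If a component of $\bdry X$ is a compressing loop, we are done. If not, cap off the inessential components of $\bdry X$ by disks in $F$. The resulting essential subsurface $X'$ has cyclic image in $\pi_1(C)$ and contains a compressing loop. It is neither a disk nor an annulus.

If $X'$ has positive genus, take the boundary of a neighborhood of two simplicial curves crossing once. This is a commutator, so it is null-homotopic in $C$. It is essential because $F$ has genus at least two. If $X'$ is planar, its boundary curves are parallel on the torus $\bdry B$ and sum to zero in $H_1(B)$. So there are at least four, and two have opposite signs. Band those two together along a simplicial arc. This proves the claim.

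The inner side of $F$ is a deformation retract of $C$, so by Dehn's lemma our curve is a meridian. Use it as $\alpha$ in lemma~\ref{collar}. \qed

\section{Proof of the main theorem}\label{s:proof}

For each topological type of connected compression body with oriented boundary and no inner tori, fix a marked {\em model}. It consists of a central ball with {\em summands} attached along disks, each a solid torus or a product $S_h\times I$. Let $\Theta$ be the group of mapping classes of its outer boundary that are supported on the one-holed tori of the solid torus summands.

Let $C$ be a marked compression body of this type, with outer marking $m$. Define $\lambda_1(C)$ to be the least $|f|_1$ such that changing $m$ to $mf$ makes $C$ isomorphic to the model. Define $\lambda_0(C)$ to be the least $|f|_0$ such that changing $m$ to $mfu$ does so for some $u\in\Theta$. For disconnected $C$, sum over components. Changing $m$ to $m'$ changes $\lambda_i$ by at most $d_i(m,m')$. Note that $\lambda_0$ vanishes on solid tori.

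\begin{lem}\label{lift}
Let $A$ be a marked compression body from a finite list, with no handlebody components. Form $C$ by gluing the outer boundary of a marked compression body $C'$ to some components of $\bdry_-A$, including all tori, so that the markings match. Then $\lambda_i(C)=O(\lambda_i(C')+1)$.
\end{lem}

\head{Proof:} Let $C^0$ be the result of gluing in the model of $C'$ instead. View $A$ as $\bdry_-A\times I$ with 1-handles attached inside one disk on each component. On the glued components, take this disk on the central ball of the model. Then $C^0$ has a fixed identification with the model of $C$ that carries solid torus summands to solid torus summands.

Suppose $fu$ makes $C'$ isomorphic to its model, where $u=1$ if $i=1$. Represent $u$, and each twist in a shortest word for $f$, away from the chosen disks. They extend over $A$, as products on $\bdry_-A\times I$ and by the identity on the handles. This gives a homeomorphism $C^0\to C$ respecting the inner markings. On $\bdry_+A$, each power of a generator has become the same power of a twist from a finite list, and $u$ has become an element of $\Theta$. \qed

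\begin{prop}\label{body}
Let $C$ be a connected marked compression body with no inner tori. If $C$ is a connected summand of a marked manifold $Z'$, then $\lambda_i(C)=O(s_i(Z'))$.
\end{prop}

\head{Proof:} Put $n=s_i(Z')$ and induct on the genus of $\bdry_+C$.

If $C$ is a solid torus, we may assume that $i=1$ and that the meridian is not a marked slope. Let $a$ be the vertex of the marked Farey triangle opposite the meridian. Fill $\bdry C$ along $a$, and double $Z'$ along any remaining boundary. The result has complexity $O(n)$, and so does its lens space summand. By theorem~\ref{lens}, $O(n)$ flips lead from the marked triangle to one containing the meridian. Thus $\lambda_1(C)=O(n)$.

Otherwise $C$ is admissible, and $n_i(C)=O(n)$ by lemma~\ref{mirror}. If $C$ is a product, use (\ref{e:size}) and lemma~\ref{product}. If not, take $F$ and $\alpha$ from lemma~\ref{meridian}, and let $C_1$ be the inner side of $F$. Lemma~\ref{product}, applied to the outer side, gives $\lambda_i(C)\le\lambda_i(C_1)+O(n)$.

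Write $C_1=A\cup C'$, where $A$ is a neighborhood of $F$ together with a disk bounded by $\alpha$. As $m^{-1}(\alpha)$ lies in a finite list, $\bdry_-A$ can be marked so that $A$ does too. Glue a mirror copy of $A$ to $C_1$ along $F$. The result has size $O(n)$. As a marked manifold it is the connected sum of the components of $C'$, with an extra $S^2\times S^1$ if $\alpha$ is non-separating. By induction $\lambda_i(C')=O(n)$, and lemma~\ref{lift} gives $\lambda_i(C_1)=O(n)$. \qed

\head{Proof:} {\em (of theorem~\ref{main})}

\ital{Bounding volume and complexity from below.} Put $n=n_i(M)$. Thus $n=\vol(M)$ if $i=0$, and $n\lesssim\Delta(M)$ if $i=1$, by proposition~\ref{twist}. Since $n$ has a universal positive lower bound, we may absorb additive constants. We claim that $\Sigma$ has a marking for which
\begin{equation}\label{e:goal}
\lambda_i(V)+\lambda_i(W)=O(n).
\end{equation}
A stabilization replaces a collar of the Heegaard surface by two compression bodies from a finite list. By lemma~\ref{lift} it preserves (\ref{e:goal}). So we may assume that $\Sigma$ is unstabilized, and take a generalized splitting as in section~\ref{s:voc}.

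The incompressible surfaces $F_j$ have disjoint embedded representatives of bounded area, obtained by perturbing least area surfaces \cite{FHS}. They have no compressing loops. By lemma~\ref{cut} they can be marked so that each component $Z$ of each $V_j\cup W_j$ has size $O(n)$. Every such $Z$ is admissible, and $n_i(Z)=O(n)$ by lemma~\ref{mirror}. Mark its splitting surface by lemma~\ref{thick}, or by copying a boundary marking if $Z$ is split as a product. By proposition~\ref{body}, all the $\lambda_i(V_j)$ and $\lambda_i(W_j)$ are $O(n)$.

We now amalgamate the first two stages. Change the markings of $\Sigma_1$ and $\Sigma_2$ so that $\lambda_i(W_1)=\lambda_i(V_2)=0$. This changes $\lambda_i(V_1)$ and $\lambda_i(W_2)$ by $O(n)$. Remove a smaller solid torus from each solid torus summand of $W_1$ and $V_2$. Elements of $\Theta$ extend over the drilled summands. So the new tori can be marked in such a way that what remains of $W_1\cup V_2$ lies in a finite list, and the removed solid tori have $\lambda_i=O(1)$.

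Amalgamation divides this remainder into two marked compression bodies $A$ and $A'$ from a finite list. One side of the amalgamated splitting consists of $A$, $V_1$ and the solid tori of $V_2$. The other consists of $A'$, $W_2$ and the solid tori of $W_1$. By lemma~\ref{lift} both have $\lambda_i=O(n)$. Repeating this at most $g$ times proves (\ref{e:goal}).

Let $m$ be the marking in (\ref{e:goal}), and let $f$ realize $\lambda_i(V)$. For $i=1$, fix a spine in the set ${\cal D}$ of the model handlebody. Its image under $mf$ lies in ${\cal D}(V)$. For $i=0$, fix a pants decomposition of the model containing the boundaries of its one-holed tori. These curves are fixed by $\Theta$, so its image under $m f$ lies in ${\cal P}(V)$. The same holds for $W$. The quasi-isometries of section~\ref{s:voc} now give
$$\delta_{\rm P}(\Sigma)=O(\vol(M))\qquad\text{and}\qquad\delta_{\rm Sp}(\Sigma)=O(\Delta(M)).$$

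\ital{Bounding volume and complexity from above.} These directions use the familiar constructions of \cite{Br2,Ag,LP1}. The pairs consisting of $V$ and a spine in ${\cal D}(V)$ form a finite list up to homeomorphism, and likewise for $W$. Each edge of the spine graph is realized by a product with boundedly many tetrahedra. Stacking these along a shortest path gives $\Delta(M)=O(\delta_{\rm Sp}(\Sigma)+1)$.

Given a shortest path from ${\cal P}(V)$ to ${\cal P}(W)$, place its curves on successive levels of a collar of $\Sigma$ and drill them out. Drill out also the cores of the solid tori into which the first and last decompositions cut $V$ and $W$. Pairs of pants divide the resulting link exterior into $\delta_{\rm P}(\Sigma)+2$ pieces from a finite list, and there are only finitely many ways to glue along a pair of pants. So $s_0(M)=O(\delta_{\rm P}(\Sigma)+1)$, and the same bound holds for $\vol(M)$. \qed

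\end{document}
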